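# Oscillatory motions in the restricted isosceles three-body problem for every angular momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paradela and Terracini proved that all sixteen combinations of Chazy's past and future final motions occur in the restricted isosceles three-body problem for almost every angular momentum $G$. We prove this for every $G\in\mathbb R$. For every $G$ we also obtain a transversal intersection of the invariant manifolds of infinity, symbolic dynamics, and a lower bound on the Hausdorff dimension of each of the sixteen classes. The same conclusions hold in the Sitnikov problem for every positive eccentricity.

## 1. Introduction

Two primaries of mass $1/2$ move on Kepler orbits of period $2\pi$ and eccentricity $e\in(0,1]$. Their distance from the centre of mass is
$$\rho(t)=\tfrac12(1-e\cos v),\qquad t=v-e\sin v .$$
Put $\sigma=\rho^2$. We study
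$$\ddot r=F(r,t):=\frac{G^2}{r^3}-\frac r{D^3},\qquad D=\sqrt{r^2+\sigma(t)},\tag{1}$$
in two cases:

* **the restricted isosceles problem:** $e=1$, $G\in\mathbb R$;
* **the Sitnikov problem:** $0<e<1$, $G=0$.

If $G\ne0$, then $r>0$. If $G=0$, then $r\in\mathbb R$ is the coordinate on the line of motion, and we consider only solutions with $D>0$, that is, without triple collision.

As $t\to+\infty$ or $t\to-\infty$, a solution has one of Chazy's four types:

* $\mathsf H$: $|r|\to\infty$ with positive limiting speed;
* $\mathsf P$: $|r|\to\infty$ and $\dot r\to0$;
* $\mathsf B$: $|r|$ is bounded;
* $\mathsf{OS}$: $\limsup|r|=\infty$ and $\liminf|r|<\infty$.

Write $X^-\cap Y^+$ for the set of points $(r,\dot r,t\bmod 2\pi)$ with past type $X$ and future type $Y$.

The forward and the backward parabolic solutions form one-parameter families, the stable and unstable manifolds of infinity. A solution that is parabolic in both directions is *transversal* if the Jacobi fields (solutions of the variational equation) tangent to these two families are linearly independent.

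### Previous results

For the isosceles problem, Guardia, Paradela, Seara and Vidal [GPSV] proved transversality, symbolic dynamics and $X^-\cap Y^+\neq\emptyset$ for **sufficiently large** $|G|$. Paradela and Terracini [PT] proved $X^-\cap Y^+\ne\emptyset$, multibump shadowing, positive entropy and non-integrability for **almost every** $G$. Their exceptional set is not explicit, and their intersection is only shown to be topologically transverse. To my knowledge these are the best results on final motions in this problem. Related variational constructions are in [KSY] for $G=0$, and in [CY] for collision-free primaries.

For the Sitnikov problem the classical results are [Si, A, Mo]. Transversality is known for small $e$, and by analyticity outside a possible discrete set of eccentricities. Gorodetski and Kaloshin [GK] proved that $\mathsf{OS}^-\cap\mathsf{OS}^+$ has dimension $3$ for a residual subset of some open set of eccentricities; see also [GMP].

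### The new result

**Theorem.** *Let $e=1$ and $G\in\mathbb R$, or let $G=0$ and $0<e<1$.*

**(a)** *Equation (1) has a transversal doubly parabolic solution $r_h$.*

**(b)** *Put $\nu=1$ if $G\neq0$ and $\nu=-1$ if $G=0$. Let $R_0,\epsilon>0$, and let $t_0\in2\pi\mathbb N$ be large enough. Then there is $N$ with the following property. For every nonempty interval $J\subset\mathbb Z$ and all integers $(l_j)_{j\in J}$ with $l_{j+1}-l_j\ge N$, some solution on $\mathbb R$ satisfies*
$$\|\nu^j\,r(2\pi l_j+\cdot)-r_h\|_{C^1[-t_0,t_0]}<\epsilon\qquad(j\in J)$$
*and $|r|>R_0$ outside these time windows. If $J$ has a last (first) element, the future (past) type can be prescribed to be $\mathsf P$ or $\mathsf H$.*

**(c)** *All sixteen sets $X^-\cap Y^+$ are nonempty. More precisely,*
$$\dim_H(X^-\cap Y^+)\ge1+\alpha(X)+\alpha(Y),$$
*where $\alpha(\mathsf P)=0$, $\alpha(\mathsf B)=\alpha(\mathsf{OS})=\frac35$ and $\alpha(\mathsf H)=1$.*

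**(d)** *The period map has a compact invariant set of positive topological entropy, and no nonconstant real-analytic first integral.*

Thus the exceptional set in [PT] is empty, and transversality does not require large $|G|$. The dimension bound is weaker than that of [GK] where the latter applies, but it holds for every parameter.

The main difficulty is to show that the two manifolds do not coincide when $G\ne0$. If they did, an analytic arc of complex parabolic solutions with real energy at $t=0$ would branch from a real solution. A Lyapunov function confines these solutions to a sector, so the arc could end only at a complex triple collision. But near such a collision the energy is not real.

Complex obstructions to separatrix connections go back to Ushiki [U], for entire maps. Continuing a branch by means of a preserved nodal property is an idea from global bifurcation theory [Ra, Da]. No result of [PT] or [GPSV] is used.

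Throughout, $c$ and $C$ are positive constants that may depend on $G$ and $e$.

## 2. Parabolic solutions

The function $\sigma$ is $C^1$, even and $2\pi$-periodic, and $\dot\sigma=\frac e2\sin v$. Let $\rho_*=\max\rho=(1+e)/2\le1$. For $t\in[\pi,\pi+1]$ we have $0\le v-\pi\le1$, so
$$\rho\ge\tfrac34\rho_*\quad\text{on }[\pi,\pi+1].\tag{2}$$

Time is always real, but we allow complex $r$ with $\operatorname{Re}r>0$. There $F$ is holomorphic, with the principal root in $D$. Define
$$E=\frac{\dot r^2}2+\frac{G^2}{2r^2}-\frac1D,\qquad K=\frac{\dot r^2}2+\frac{G^2}{2r^2}-\frac1r,\qquad K_1=\frac{\dot r^2}2+\frac{G^2}{2r^2}-\frac1{\sqrt{r^2+\rho_*^2}}.$$
Then $\dot E=\dot\sigma/(2D^3)$. Along a real solution with $r>0$ and $\dot r\ge0$, $K$ is nondecreasing and $K_1$ is nonincreasing.

For $G\ne0$, real solutions exist for all time. Indeed $|\dot E|\le|\dot\rho|r^{-2}\le C|\dot\rho|(E+C)$ and $\dot\rho\in L^1_{\rm loc}$, so Gronwall's inequality applies.

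Put $p=r\dot r$, $u=\frac16p^3+\frac12G^2p$ and $f=r^{-2}-rD^{-3}$. Then $f=O(|r|^{-4})$ for large $|r|$, and direct computation gives
$$p^2+G^2=2r(1+rK),\qquad \dot K=pf/r,\qquad \dot u=(1+rK)(1+2rK+r^2f).\tag{3}$$

We need a complex version of McGehee's stable manifold [Mc].

**Lemma 1.** *There are $L$ and solutions $r(t;s)$, defined for $s\in\mathbb C$ and $\operatorname{Re}(t+s)>L$, such that $u-t\to s$ as $t\to\infty$. They are holomorphic in $s$ and real for real $s$. With $\tau=t+s$ and $\xi=\partial_sr$, uniformly as $\operatorname{Re}\tau\to\infty$,*
$$r\sim\tfrac12(6\tau)^{2/3},\qquad \dot r\sim\xi\sim2(6\tau)^{-1/3},\qquad\dot\xi\to0.\tag{4}$$
*Every real solution with $r\to+\infty$ and $\dot r\to0$ as $t\to+\infty$ is $r(\cdot;s)$ for exactly one real $s$.*

*Proof.* For $\operatorname{Re}u$ large and $|K|<|u|^{-1}$, we can solve holomorphically for $p\sim(6u)^{1/3}$ and $r\sim p^2/2$. The equation becomes $\dot u=1+\Phi_1$, $\dot K=\Phi_2$, where
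$$\Phi_1=O(|u|^{2/3}|K|+|u|^{-4/3}),\qquad\Phi_2=O(|u|^{-3}).$$

Let $\operatorname{Re}(t_1+s)>L$. Write $u=\tau+\phi_1$ and $K=\tau^{-11/6}\phi_2$, with $\phi$ in the open unit ball of $C_b([t_1,\infty),\mathbb C^2)$. The map
$$\phi\mapsto\Big(-\int_t^\infty\Phi_1,\ -\tau^{11/6}\int_t^\infty\Phi_2\Big)$$
is holomorphic in $(\phi,s)$ and has norm at most $CL^{-1/6}$. For large $L$, Cauchy's estimate makes it a contraction on the ball of radius $1/2$. It therefore has a unique fixed point in the unit ball, holomorphic in $s$ and real for real $s$.

The fixed point satisfies $u=\tau+o(1)$ and $K=O(|\tau|^{-2})$. Cauchy's estimate in $s$ gives $\partial_su\to1$, $\partial_sK=O(|\tau|^{-2})$ and $\dot\xi\to0$. Now (4) follows from
$$\partial_su=\tfrac12(p^2+G^2)\,\partial_sp,\qquad(1+2rK)\xi=p\,\partial_sp-r^2\partial_sK .$$

A real solution with $r\to+\infty$ and $\dot r\to0$ eventually has $\dot r>0$, since $F<0$ for large $r$. Integrating $\dot K=\dot rf$ gives $K=O(r^{-3})$, hence $\dot u=1+O(u^{-4/3})$. So $u-t$ has a limit $s$, and $K=O(t^{-2})$. For large $t_1$ this solution is the fixed point above. ∎

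**Lemma 2.** *There is a forward parabolic solution with $\dot r>0$ on $(\pi,\infty)$ such that $\dot r(\pi)=0$ if $G\neq0$, and $r(\pi)=0$ if $G=0$.*

*Proof.* Call a solution *outgoing* if $r>0$ and $\dot r\ge0$ on $(\pi,\infty)$. An outgoing solution tends to infinity. Otherwise its translates by $2\pi n$ would converge to a positive constant solution, and there is none. Since $F<0$ for large $r$, $\dot r$ has a limit. Therefore $K_1\ge\lim K_1\ge0$.

If $r>G^2/2$, $\dot r>0$ and $K>0$ at some time, then $\dot r^2/2\ge K>0$ ever after. An outgoing hyperbolic solution eventually satisfies this open *escape condition*.

*Case $G\ne0$.* Let $\mathcal M$ be the set of $a>0$ for which the solution with $r(\pi)=a$, $\dot r(\pi)=0$ is outgoing. It is closed in $(0,\infty)$, and bounded because $K_1(\pi)\ge0$. It contains $a=G^2/2$. Indeed, for this value $\ddot r(\pi)>0$ and $K(\pi)=0$, so afterwards $\dot r^2/2\ge 1/r-G^2/(2r^2)>0$.

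Take $a=\max\mathcal M$. Since $K_1\ge0$,
$$\tfrac12(r^2)^{\cdot\cdot}=\dot r^2+\frac{G^2}{r^2}-\frac{r^2}{D^3}\ge\frac2{\sqrt{r^2+1}}-\frac1D .$$
The right side is positive if $r^2>1/3$. If $r^2\le1/3$ and $t\in[\pi,\pi+1]$, it is at least $\sqrt3-\frac43>\frac13$ by (2). Hence $r(\pi+1)^2>1/3$, and $(r^2)^{\cdot\cdot}>0$ on $[\pi,\infty)$.

So $\ddot r(\pi)>0$ and $\dot r>0$ on $(\pi,\infty)$. If the solution were hyperbolic, the escape condition would make $a$ an interior point of $\mathcal M$. It is therefore parabolic.

*Case $G=0$.* Let $\mathcal M$ be the set of $b>0$ for which the solution with $r(\pi)=0$, $\dot r(\pi)=b$ is outgoing. By (2), $F$ is bounded for $t\in[\pi,\pi+1]$, so the escape condition shows that $\mathcal M$ contains all large $b$. Outgoing solutions satisfy $\dot r\ge\sqrt2(r^2+1)^{-1/4}$, so $\mathcal M$ is a closed subset of $[\sqrt2,\infty)$. As before, its minimum gives a parabolic solution. ∎

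## 3. Proof of (a) for $G=0$

Let $0<e\le1$, and let $r$ be the solution of Lemma 2. Since $r(2\pi-t)=-r(t)$, it is doubly parabolic. Its two tangent Jacobi fields are $\xi(t)$ and $\xi(2\pi-t)$. We must show that $\xi(\pi)\dot\xi(\pi)\ne0$.

From $K\le0\le K_1$ we have
$$\sqrt2\,(r^2+\rho_*^2)^{-1/4}\le\dot r\le\sqrt{2/r}\qquad(t>\pi).$$
Let $r(t_*)=\rho_*/\sqrt2$. Integration gives
$$t_*-\pi<\tfrac35\rho_*^{3/2},\qquad r(\pi+\tfrac65)<2,\qquad r(2\pi)>3.\tag{5}$$
For the last inequality, Jensen's inequality gives $2^{-1/2}\int_0^3(r^2+1)^{1/4}dr\le3$.

For $t\ge t_*$ we have $F_r=(2r^2-\sigma)D^{-5}\ge0$. By (4) and convexity, $\xi$ is positive and decreasing on $[t_*,\infty)$.

On $[\pi,t_*]$, (2) gives $F_r\ge-\lambda^2$ with $\lambda=(4/(3\rho_*))^{3/2}$, and $\lambda(t_*-\pi)<1$. Sturm comparison yields $\xi(t)\ge\xi(t_*)\cos\lambda(t_*-t)>0$ there. In particular $\xi(\pi)>0$.

Let $h=rD^{-5}$. Then $(\ddot r\xi-\dot r\dot\xi)^{\cdot}=F_t\xi=\frac32\dot\sigma h\xi$, and $\ddot r(\pi)=0$. Integrate over $[\pi,\infty)$ and pair the times $t$ and $4n\pi-t$:
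$$\dot r(\pi)\dot\xi(\pi)=-\frac32\sum_{n\ge1}\int_{(2n-1)\pi}^{2n\pi}|\dot\sigma(t)|\,\big[(h\xi)(t)-(h\xi)(4n\pi-t)\big]\,dt .$$

Paired times have the same $\sigma$, and $h$ decreases in $r$ when $4r^2\ge\sigma$. So the bracket is nonnegative for $t\ge\pi+\frac35$. By (5):

* on $[\pi,\pi+\frac35]$ it is at least $-\xi(2\pi)/81$;
* on $[\pi+\frac35,\pi+\frac65]$ it is at least $(2\cdot5^{-5/2}-\frac1{81})\,\xi(2\pi)>\xi(2\pi)/81$.

Since $|\dot\sigma|$ increases on $[\pi,\pi+\frac65]$, the sum is positive. Hence $\dot\xi(\pi)<0$. ∎

## 4. Complex parabolic solutions

In Sections 4 and 5, $e=1$ and $G\ne0$. We may assume $G>0$.

Let $\Omega$ be the set of $s\in\mathbb C$ for which $r(\cdot;s)$ extends to $[0,\infty)$ with $\operatorname{Re}r>0$. It is open and contains $\mathbb R$. The functions
$$x(s)=r(0;s),\qquad y(s)=\dot r(0;s)$$
are holomorphic on $\Omega$. Their derivatives never vanish together, since $\xi\not\equiv0$.

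Let $\Sigma=\{r\neq0:\ 0<\arg r<\pi/4\}$. We have
$$\operatorname{Im}r(t;s)=\int_0^{\operatorname{Im}s}\operatorname{Re}\xi(t;\operatorname{Re}s+i\eta)\,d\eta$$
for large $t$. So (4) implies:

$(*)$ *For each bounded set of $s$ with $\operatorname{Im}s>0$, there is $T$ such that $r(t;s)\in\Sigma$ for all $t\ge T$.*

Define
$$\mathcal A=\{s\in\Omega:\ \operatorname{Im}s>0,\ \ x(s)\in\mathbb R,\ \ y(s)\in i\mathbb R,\ \ r(t;s)\in\Sigma\text{ for all }t>0\}.$$
For $s\in\mathcal A$ write $r(0)=a>0$ and $\dot r(0)=ib$. Then $b>0$, because $b=0$ would make the solution, and hence $s$, real. All constants below are independent of $s\in\mathcal A$.

**Lemma 3.** *For $s\in\mathcal A$, the function $\operatorname{Im}r^4$ is increasing, and*
$$|r(t)|\ge c\max(t^{1/2},t^{2/3})\qquad(t>0).$$

*Proof. Step 1: a Lyapunov function.* Let $\theta=\arg r$ and $\varphi=\arg D$. In $\Sigma$ we have $0<\varphi\le\theta$ and $|r|\le|D|\le1+|r|$. Put
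$$m=\operatorname{Im}r^4>0,\qquad Q=\operatorname{Im}(\dot r\,\bar r^{-3}).$$
Then $\dot m=4|r|^6Q$. The centrifugal term drops out of $\dot Q$, and
$$\dot Q=-|r|^{-2}|D|^{-3}\sin(4\theta-3\varphi)-3m|\dot r|^2|r|^{-8}.$$
Since $\theta\le4\theta-3\varphi\le4\theta<\pi$, concavity of the sine gives $\sin(4\theta-3\varphi)\ge\frac14\sin4\theta$. Thus $\dot Q\le-m\kappa$, where
$$\kappa=\tfrac14|r|^{-6}|D|^{-3}+3|\dot r|^2|r|^{-8}.$$
As $Q\to0$ at infinity, $Q>0$. Hence $m$ increases.

The positive function $V=Q/m$ satisfies $\dot V\le-\kappa-4|r|^6V^2$. In particular $\dot V\le-\kappa$ and $(1/V)^\cdot\ge4|r|^6$. Therefore
$$\int_t^\infty\kappa\le V(t)\le\frac1{4S(t)},\qquad S(t):=\int_0^t|r|^6 .\tag{6}$$

*Step 2: a lower bound in the mean.* Let $\mu$ be the mean of $|r|$ on an interval of length $\ell\le1$ in $[0,\infty)$. We claim that $\mu\ge c\,\ell^{1/2}$.

The function $U=\operatorname{Re}(\exp(3\pi i/8)\,r)$ satisfies
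$$\ddot U\ge G^2\cos(3\pi/8)|r|^{-3}-|r|^{-2}\ge c|r|^{-3}-C .$$
Integrate this against a smooth probability density $\chi$, compactly supported in the interval, with $\chi\le C\ell^{-1}$ and $|\ddot\chi|\le C\ell^{-3}$. Integration by parts and Jensen's inequality give $\mu^{-3}\le C(1+\mu\ell^{-2})$. This proves the claim. By Hölder's inequality, $S(t)\ge ct^4$ for $t\le1$.

*Step 3: $t\le1$.* By Step 2, some $t'\in[t,2t]$ has $|r(t')|\ge ct^{1/2}$. By Cauchy–Schwarz and (6),
$$|r(t)|^{-3}\le|r(t')|^{-3}+3\int_t^{2t}|\dot r||r|^{-4}\le Ct^{-3/2}+C\sqrt{t/S(t)}\le Ct^{-3/2}.$$

*Step 4: $t\ge1$.* We have $\kappa\ge|\dot r||r|^{-7}(1+|r|)^{-3/2}$. After time $t$, the modulus $|r|$ passes from $|r(t)|$ to $2|r(t)|$. So (6) gives
$$S(t)\le C|r(t)|^6(1+|r(t)|)^{3/2}.$$
Since $S(t)\ge S(1)\ge c$, we get $|r(t)|\ge c$, and then $S\le C|r|^{15/2}=C\dot S^{5/4}$. Integration yields $S\ge ct^5$, and so $|r|\ge ct^{2/3}$. ∎

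The next lemma uses the collision of the primaries at $t=0$, through
$$\dot\sigma(t)\sim\tfrac12(6t)^{1/3}\quad(t\downarrow0),\qquad|\dot\sigma(t)|\le C\min(t^{1/3},1)\quad(t\ge0).$$

**Lemma 4.** *The closure of $\mathcal A$ is a compact subset of $\Omega$, contained in $\mathcal A\cup\mathbb R$.*

*Proof. Step 1: upper bounds.* Since $E\to0$,
$$E(t)=-\int_t^\infty\frac{\dot\sigma}{2D^3}.\tag{7}$$
Lemma 3 gives $|E(t)|\le C\min(t^{-1/6},t^{-1})$. Hence $\dot p=2E+2/D-r^2/D^3$ is $O(t^{-2/3})$ on $(0,\infty)$. With $\beta=ab$, it follows that
$$p=i\beta+O(t^{1/3}),\qquad r^2=a^2+2i\beta t+O(t^{4/3}).\tag{8}$$
Taking real parts gives $a^2\le|r|^2+Ct^{4/3}\le C|r|^2$. Together with Lemma 3,
$$|D|^2\ge|r|^2\ge c\,(a^2+t+t^{4/3}).\tag{9}$$
Inserting this in (7) gives two bounds:
$$|E(0)|\le C\int_0^\infty\frac{t^{1/3}dt}{(a^2+t)^{3/2}}\le Ca^{-1/3},\qquad|E(0)|\le C\int_0^\infty\frac{dt}{(a^2+t^{4/3})^{3/2}}\le Ca^{-3/2}.$$
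On the other hand, $D(0)=a$, so $E(0)$ is **real** and
$$0<\beta^2=G^2-2a-2a^2E(0)=G^2-2a+O\big(\min(a^{5/3},a^{1/2})\big).$$
Thus $a$ and $\beta$ are bounded above, and $\beta\to G$ if $a\to0$.

*Step 2: $a$ is bounded away from zero.* Suppose $a\to0$ along a sequence in $\mathcal A$. Substitute $t=a^2\tau$ in the integral for $E(0)$. By (8), $D^2/a^2\to1+2iG\tau$ for each $\tau$. By (9), dominated convergence applies with majorant $C\tau^{1/3}(1+\tau)^{-3/2}$. Therefore
$$a^{1/3}E(0)\to-\frac{6^{1/3}}4\int_0^\infty\frac{\tau^{1/3}d\tau}{(1+2iG\tau)^{3/2}}=-\frac{6^{1/3}\exp(-2\pi i/3)}{4\,(2G)^{4/3}}\int_0^\infty\frac{\tau^{1/3}d\tau}{(1+\tau)^{3/2}},$$
where the equality comes from rotating the ray of integration. The limit is not real, a contradiction. Hence $a\ge c$, and $b\le C$.

*Step 3: $s$ is bounded.* For $t\ge1$, (8) and (9) give $|r|\asymp t^{2/3}$ and $|p|\le Ct^{1/3}$. By (3) and $K\to0$, we get $|K|\le Ct^{-2}$ and $|\dot u-1|\le Ct^{-4/3}$. So $s=u(1)-1+\int_1^\infty(\dot u-1)$ is bounded.

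*Step 4: limits.* Let $s_n\in\mathcal A$ converge to $s$. Passing to a subsequence, $(a_n,b_n)\to(a,b)$. The solutions stay in $\overline\Sigma\cap\{|r|\ge c\}$, where $F$ is regular and bounded. They therefore converge locally uniformly on $[0,\infty)$ to a solution in this set. It equals $r(\cdot;s)$ for large $t$, so $s\in\Omega$.

If $s$ is not real, then $b>0$. The function $m=\operatorname{Im}r^4$ is nondecreasing, with $m(0)=0$ and $\dot m(0)=4a^3b>0$. So $r(t)\in\Sigma$ for $t>0$, and $s\in\mathcal A$. ∎

## 5. The manifolds cross for every $G\ne0$

In the section $t=0$, the stable manifold is the injectively immersed analytic curve $\gamma(s)=(x(s),y(s))$, $s\in\mathbb R$. By time reversal, the unstable manifold is $\gamma^*=(x,-y)$.

By (4), $y(s)>0$ for large $s$. The solution of Lemma 2 is even about $\pi$, so it has $\dot r(0)<0$. Hence
$$s_0=\sup\{s\in\mathbb R:\ y(s)<0\}$$
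is finite, $y$ has a zero of odd order at $s_0$, and $y\ge0$ on $[s_0,\infty)$.

**Proposition 5.** *The curves $\gamma$ and $\gamma^*$ have contact of finite odd order at $\gamma(s_0)$. Order one means transversality.*

*Proof.* If $x'(s_0)\ne0$, the curves are locally the graphs over $x$ of two opposite functions with a zero of odd order, and we are done.

Otherwise $y'(s_0)>0$, and the curves are locally $x=g(y)$ and $x=g(-y)$, with $g$ real-analytic. The difference $g(y)-g(-y)$ is odd, so we are done unless $g$ is even. Assume that $g$ is even. We derive a contradiction.

*Step 1: $y$ changes sign on $\mathbb R$ only at $s_0$.* Let $(s_-,s_0]$ be the largest interval carrying a continuous decreasing function $\iota$ with $\iota(s_0)=s_0$ and $\gamma=\gamma^*\circ\iota$. Such an interval exists because $g$ is even.

Suppose $s_->-\infty$. Since $x(s)\to\infty$ as $s\to+\infty$, the function $\iota$ has a finite limit $s_+$ at $s_-$. The regular analytic arcs $\gamma$ near $s_-$ and $\gamma^*$ near $s_+$ share a half-arc, so they coincide. Then $\iota$ extends beyond $s_-$, which is impossible. Hence $s_-=-\infty$, and $y\le0$ on $(-\infty,s_0]$.

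*Step 2: $\xi(t;s_0)>0$ for $t>0$.* We use secants, as in Hopf's proof of the theorem of turning tangents. For $s>s_0$ put
$$w(t,s)=\frac{r(t;s)-r(t;s_0)}{s-s_0},\qquad w(t,s_0)=\xi(t;s_0).$$
By (4) there is $T$ such that $w>0$ for $t\ge T$ and $s\ge s_0$. By uniqueness of solutions, $w+i\dot w$ never vanishes. Let $\Theta$ be its continuous argument on $[0,T]\times[s_0,\infty)$, normalized by $|\Theta(T,s)|<\pi/2$.

For large $s$ we have $w>0$ on $[0,T]$, so $|\Theta(0,s)|<\pi/2$. For all $s\ge s_0$ we have $\dot w(0,s)\ge0$. By continuity, $\Theta(0,s)\in[0,\pi]$ for all $s\ge s_0$. Since $x'(s_0)=0$, this gives $\Theta(0,s_0)=\pi/2$.

Whenever $w=0$ we have $\dot\Theta=-1$. So $\Theta(\cdot,s_0)$ can cross $\pm\pi/2$ only downwards. It ends above $-\pi/2$, hence it stays in $(-\pi/2,\pi/2)$ on $(0,T]$.

*Step 3: near $s_0$, the set $\mathcal A$ is exactly one half-arc.* The function $y$ is a holomorphic coordinate near $s_0$. Points of $\mathcal A$ near $s_0$ must lie on the half-arc $\{y=ib,\ b>0\}$.

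Conversely, on this half-arc $\operatorname{Im}s>0$, and $x=g(ib)$ is real because $g$ is even. Take $T$ from $(*)$. As $b\to0$,
$$\frac{\operatorname{Im}r(\cdot;s)}{\operatorname{Im}s}\to\xi(\cdot;s_0)\quad\text{in }C^1[0,T].$$
All these functions vanish at $t=0$. The limit has positive derivative there and is positive on $(0,T]$. So for small $b$ we have $r(t;s)\in\Sigma$ on $(0,T]$, and $(*)$ gives $s\in\mathcal A$.

*Step 4: $s_0$ is the only real point of $\overline{\mathcal A}$.* Let $s_n\in\mathcal A$ tend to $s_1\in\mathbb R$. Then $y(s_1)$ is both real and imaginary, so it is zero. Also $x'(s_1)=\lim\operatorname{Im}x(s_n)/\operatorname{Im}s_n=0$. Thus $y'(s_1)\ne0$, and $s_1=s_0$ by Step 1.

*Step 5: local structure of $\mathcal A$.* Near any of its points, $\mathcal A$ coincides with $\{\operatorname{Im}x=0,\ \operatorname{Re}y=0\}$. Indeed, on this set the sector condition persists for small $t$ because $b>0$, for large $t$ by $(*)$, and in between by continuity.

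One of $x,y$ is a local coordinate, so one of these two equations defines a regular analytic arc. On that arc the other equation is real-analytic. Hence near each of its points, $\mathcal A$ is either a single point or a whole open arc.

By Lemma 4 and Steps 3–5, the non-isolated points of $\overline{\mathcal A}$ form a compact one-dimensional manifold whose boundary is the single point $s_0$. A compact one-dimensional manifold has an even number of boundary points. This is the required contradiction. ∎

## 6. Long excursions

We return to all parameters in the Theorem. Fix $R$ such that, for $r\ge R$ and all $t$,
$$F\le-\tfrac12r^{-2},\qquad F_r>0,\qquad-Cr^{-4}\le F_{rr}<0 .$$

By Lemma 1, for large real $s$ we may use $x=r(0;s)$ as the parameter. This gives parabolic solutions $r^x>R$ on $[0,\infty)$ with $r^x(0)=x$. Put $Y(x)=\dot r^x(0)$, and in this section let $\xi=\partial_xr^x$. Fix a compact interval $I$ of such values $x$. Constants may now depend on $I$. For $x\in I$ and $t\ge0$,
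$$r^x\asymp(1+t)^{2/3},\qquad\dot r^x\asymp\xi\asymp(1+t)^{-1/3}.$$
Also $\xi(0)=1$, and $\xi$ is convex and decreasing.

If $r(0)=x$ and $\dot r(0)>Y(x)$, then $r-r^x$ is convex and increasing. So $r$ is forward hyperbolic.

**Lemma 6.** *For $x,x'\in I$ and large $T\in2\pi\mathbb N$, there is a unique solution $r\ge R$ on $[0,T]$ with $r(0)=x$ and $r(T)=x'$. It is concave, and $\max r\asymp T^{2/3}$. The function $\varepsilon_T(x,x')=Y(x)-\dot r(0)$ is $C^1$ and satisfies*
$$\varepsilon_T\asymp T^{-2/3},\qquad|\nabla\varepsilon_T|\le CT^{-2/3},\qquad|\partial_{x'}\varepsilon_T|\ge cT^{-5/3}.$$
*Moreover $Y(x')+\dot r(T)=\varepsilon_T(x',x)$.*

*Proof.* The constant $R$ and $r^x$ are ordered lower and upper solutions, so a solution exists between them. Since $F_r>0$, the maximum principle gives uniqueness and nondegeneracy, and hence smooth dependence on $(x,x')$. The last assertion follows from the reversal $t\mapsto T-t$.

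Let $t_a$ be the maximum point of $r$. For $t'\le t\le t_a$ we have $\dot r(t')\ge(t-t')/(2r(t)^2)$, so $r(t)^3\ge t^2/4$. Thus $r\ge c(1+t)^{2/3}$ on $[0,t_a]$, and the same holds from the other end. Together with $r\le r^x$, this gives $\max r\asymp T^{2/3}$, $t_a\ge cT$ and $\dot r(t_a)=0$.

Put $\delta=r^x-r\ge0$, $q_0=F_r(r^x,t)$ and $q=F_r(r,t)$. Then $\ddot\delta=\bar q\delta$ with $q_0\le\bar q\le q$. Let $\chi$ solve $\ddot\chi=q\chi$ with $\chi(0)=0$ and $\dot\chi(0)=1$.

For $\zeta\in\{\delta,\chi\}$ set $\omega=\dot\zeta\xi-\zeta\dot\xi$. Then
$$\omega(0)=\dot\zeta(0),\qquad0\le\dot\omega\le(q-q_0)\zeta\xi,\qquad\zeta=\xi\int_0^t\omega\,\xi^{-2}.$$
Let $\Xi=\xi\int_0^t\xi^{-2}$, so that $\Xi\le C(1+t)^{4/3}$ and $\Xi(T)\ge cT^{4/3}$. The ratio $\zeta/\Xi$ is a weighted mean of the nondecreasing function $\omega$ over $[0,t]$. It is therefore nondecreasing and lies between $\omega(0)$ and $\omega(t)$.

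Since $\delta(T)\le CT^{2/3}$, we obtain $\varepsilon_T\le\delta/\Xi\le CT^{-2/3}$. Consequently, on $[0,t_a]$,
$$q-q_0\le Cr^{-4}\delta\le CT^{-2/3}(1+t)^{-4/3}.\tag{10}$$
For both choices of $\zeta$ this gives $\dot\omega\le CT^{-2/3}(1+t)^{-1/3}\omega$. By Gronwall's inequality, $\omega(t_a)\le C\omega(0)$. As $\dot\xi<0$,
$$\zeta(t_a)\le CT^{4/3}\dot\zeta(0),\qquad0\le\dot\zeta(t_a)\le CT^{1/3}\dot\zeta(0).\tag{11}$$
Since $\dot\delta(t_a)=\dot r^x(t_a)\ge cT^{-1/3}$, we get $\varepsilon_T=\dot\delta(0)\ge cT^{-2/3}$.

By reversal, the Jacobi field $\tilde\chi$ with $\tilde\chi(T)=0$ and $\dot{\tilde\chi}(T)=-1$ obeys the same bounds at $t_a$ as $\chi$, in absolute value. The constant Wronskian $\dot\chi\tilde\chi-\chi\dot{\tilde\chi}$ equals $\chi(T)$, so $\chi(T)\le CT^{5/3}$ by (11). Convexity gives $\chi(T)\ge T$. Since $\partial_{x'}\varepsilon_T=-1/\chi(T)$, both bounds on this derivative follow.

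Finally let $\eta=\partial_xr$. Both $\eta$ and $\xi$ are convex and decreasing with values in $[0,1]$, so their derivatives at $t_a$ are at most $1/t_a$ in absolute value. The Wronskian $\dot\xi\eta-\xi\dot\eta$ equals $\partial_x\varepsilon_T$ at $t=0$ and has derivative $(q_0-q)\xi\eta$. By (10),
$$|\partial_x\varepsilon_T|\le\frac2{t_a}+\int_0^{t_a}(q-q_0)\le CT^{-2/3}.\qquad∎$$

## 7. End of the proof

Let $r_h$ be a doubly parabolic solution, and let $t_0\in2\pi\mathbb N$ be large. A *window* is a solution on $[-t_0,t_0]$ close to $r_h$. For a window $z$ define
$$x^\pm=|z(\pm t_0)|,\qquad d^\pm=Y(x^\pm)\mp\frac{d|z|}{dt}(\pm t_0).$$
Choose $I$ to contain all these values $x^\pm$.

Each of $(x^+,d^+)$ and $(x^-,d^-)$ is an analytic chart on the two-dimensional space of windows. The curves $\{d^+=0\}$ and $\{d^-=0\}$ are the stable and unstable arcs through $r_h$. A window with $d^+<0$ is forward hyperbolic, and one with $d^-<0$ is backward hyperbolic.

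Windows $z$ and $z'$ are joined into one solution by an excursion of length $T$ exactly when
$$d^+(z)=\varepsilon_T\big(x^+(z),x^-(z')\big),\qquad d^-(z')=\varepsilon_T\big(x^-(z'),x^+(z)\big).\tag{12}$$
When $G=0$, the solution of Section 3 changes sign once, and successive windows are taken with alternating signs. This is allowed because $F$ is odd in $r$.

### Proof of (a) for $G\ne0$

We turn the contact of odd order $k$ in Proposition 5 into a transversal intersection, as is classical for hyperbolic saddles (compare [CR]). If $k=1$ there is nothing to prove, so let $k\ge3$.

The two arcs are then tangent. Write the unstable arc as $d^+=\psi_+(x^+)$ and the stable arc as $d^-=\psi_-(x^-)$. Each $\psi_\pm$ has a zero of order $k$. On a small closed interval around that zero, $\psi_\pm$ has opposite signs at the endpoints and $|\psi_\pm'|\ge c|\psi_\pm|^{1-1/k}$.

For large $T$, the Poincaré–Miranda theorem gives a solution of
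$$\psi_+(x)=\varepsilon_T(x,x'),\qquad\psi_-(x')=\varepsilon_T(x',x).\tag{13}$$
By (12), this is a doubly parabolic solution with two windows. At this solution, Lemma 6 gives
$$|\psi'_\pm|\ge cT^{-\frac23(1-1/k)},\qquad|\nabla\varepsilon_T|\le CT^{-2/3}.$$
So the Jacobian of (13) is invertible for large $T$.

Suppose a Jacobi field is tangent to both manifolds. Its values at the two ends of the excursion lie in the kernel of this Jacobian, so they vanish. Since $F_r>0$ along the excursion, the field is zero. The solution is therefore transversal. ∎

### Proof of (b)

Let $r_h$ now be the transversal solution, and choose $t_0$ and $I$ for it, with $|r_h(\pm t_0)|>R_0$. By transversality, $(d^-,d^+)$ is a chart. Let $Z=[-\delta_0,\delta_0]^2$ be a small box in this chart.

Given $(l_j)$, put $T_j=2\pi(l_{j+1}-l_j)-2t_0$. We seek $(z_j)\in Z^J$ such that each pair $(z_j,z_{j+1})$ satisfies (12) with $T=T_j$. At a first index we prescribe $d^-=c^-$, and at a last index $d^+=c^+$, where $c^\pm\in[-\delta_0,0]$.

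These equations have the form $(d_j^-,d_j^+)_j=\mathcal F((z_j)_j)$. By Lemma 6 there is $T_*\in2\pi\mathbb N$ such that, if all $T_j\ge T_*$, then $\mathcal F$ maps $Z^J$ into itself with Lipschitz constant at most $1/2$ in the supremum norm. So there is a unique solution.

For small $\delta_0$ the windows are $\epsilon$-close to $r_h$. The excursions and tails stay above $\min_Zx^\pm>R_0$. A tail is parabolic if $c^\pm=0$ and hyperbolic if $c^\pm<0$. ∎

### Proof of (c)

In a direction where $J$ is infinite, Lemma 6 shows that the type is $\mathsf B$ if the $T_j$ are bounded and $\mathsf{OS}$ otherwise. So all sixteen sets are nonempty.

For the dimension bound we use two facts, valid for small $\delta_0$. Both also hold with time reversed.

**(F1)** *The compact sets $Z_T=\{z\in Z:\ (12)\text{ holds for some }z'\in Z\}$ are pairwise disjoint.*

Suppose $z\in Z_T\cap Z_{T'}$ with $T<T'$. The two excursions have the same initial data, so they are one concave solution, and $\dot r(T)\le-c$. Hence $r(T)-r(T')\ge2\pi c$. This exceeds the diameter of $x^-(Z)$, a contradiction.

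**(F2)** *If $(z,z')$ and $(\tilde z,\tilde z')$ satisfy (12) with the same $T$, then $|z'-\tilde z'|\le CT^{5/3}|z-\tilde z|$.*

The first equation of (12), the mean value theorem and $|\partial_{x'}\varepsilon_T|\ge cT^{-5/3}$ bound the change in $x^-(z')$. The second equation then bounds the change in $d^-(z')$. Since $(x^-,d^-)$ is a chart, (F2) follows.

Fix a large integer $M$, and take $0\in J$ and $l_0=0$. Choose the data in the two time directions independently, according to the desired type:

* $\mathsf P$: $J$ ends at $0$, and $c^\pm=0$.
* $\mathsf H$: $J$ ends at $0$, and $c^\pm$ is uniform in $[-\delta_0,0)$.
* $\mathsf B$: $J$ is infinite, and the numbers $T_j/2\pi$ are independent and uniform in $\{M,\dots,2M-1\}$.
* $\mathsf{OS}$: as for $\mathsf B$, except that for each $i\ge1$ the $i^2$-th excursion from window $0$ has length $2\pi(M+i)$.

Sparse insertion of long excursions is also the device used in [GK].

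Suppose two outcomes have $|z_0-\tilde z_0|\le\varrho$. In a direction of type $\mathsf H$, their values $c^\pm$ differ by at most $\varrho$.

In a direction of type $\mathsf B$ or $\mathsf{OS}$, suppose their lengths first differ after $n$ common excursions. The differing lengths belong to a fixed finite set. By (F1), the windows just before them are at distance at least some $c_M>0$. By (F2),
$$\varrho\ge c_M\Lambda^{-n-o(n)},\qquad\Lambda=CM^{5/3},$$
with $C$ independent of $M$. Any given admissible choice of the first $n$ lengths has probability $M^{-n+o(n)}$.

It follows that the law of $z_0$ gives every set of diameter $\varrho$ mass at most $\varrho^{\alpha^-+\alpha^+-o(1)}$ as $\varrho\to0$. Here $\alpha^\pm$ is $0$ for $\mathsf P$, is $1$ for $\mathsf H$, and is $\log M/\log\Lambda$ for $\mathsf B$ and $\mathsf{OS}$.

By the mass distribution principle, the section $t=0$ of $X^-\cap Y^+$ has dimension at least $\alpha^-+\alpha^+$. As $M\to\infty$, $\log M/\log\Lambda\to3/5$. The flow direction adds one to the dimension. ∎

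### Proof of (d)

Take $J=\mathbb Z$ and $T_j\in\{T_*,T_*+2\pi\}$. The states of these solutions at times in $2\pi\mathbb Z$ form a compact invariant set. By (F1), the $2^n$ choices of $T_0,\dots,T_{n-1}$ give orbits that separate by a fixed distance within $Cn$ iterates. So the entropy is positive.

Now let $\mathcal J$ be an analytic first integral. By uniqueness, the solution with $J=\mathbb Z$ and all $T_j=T_*$ is a constant sequence $z_*$. Take instead $J=\{0,1,\dots\}$, any $c^-\in[-\delta_0,0]$, $T_0=T$, and $T_j=T_*$ for $j\ge1$. The contraction estimate gives
$$\limsup_j|z_j-z_*|\le\tfrac12\limsup_j|z_j-z_*|,$$
so $z_j\to z_*$. Passing to the limit along even $j$ gives $\mathcal J(z_0)=\mathcal J(z_*)$.

Here $z_0=(c^-,d_0^+)$, and $0<d_0^+\to0$ as $T\to\infty$. By analyticity, $\mathcal J=\mathcal J(z_*)$ on the whole segment $\{d^-=c^-\}\cap Z$. These segments fill a set with nonempty interior, so $\mathcal J$ is constant. ∎
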